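\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf{1}}

\title{A proof of Sokal's $2\Delta$ conjecture on the zeros of the chromatic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $\Delta\geq 3$ all complex zeros of the chromatic polynomial of a graph of maximum degree at most $\Delta$ lie in the disk $|q-1|<2\Delta-3$. This confirms Sokal's conjecture that they have modulus at most $2\Delta$. The best previous bound was $4.25\Delta$, due to Bencs and Regts. For graphs of large girth we show that the constant $2$ can be replaced by $1.77$.

The proof does not use tree-generating functions. We regard a ratio of chromatic polynomials as a function on the family of all induced subgraphs, and we inductively bound the $\ell^1$-norm of its M\"obius coefficients.
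\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the location of the complex zeros of the chromatic polynomial $\chi_G(q)$, the polynomial whose value at a positive integer $q$ counts the proper $q$-colorings of a finite simple graph $G$. We call them the \emph{chromatic zeros} of $G$. Greedy coloring shows that no integer larger than the maximum degree $\Delta(G)$ is a chromatic zero. Biggs, Damerell and Sands~\cite{BDS} and Brenti, Royle and Wagner~\cite{BRW} asked whether the maximum degree also controls the remaining zeros.

Sokal~\cite{Sok01} answered this by showing that all chromatic zeros have modulus at most $K\Delta(G)$ with $K=7.97$. The constant was lowered to $6.91$ by Fern\'andez and Procacci~\cite{FP08}, to $5.94$ by Jenssen, Patel and Regts~\cite{JPR}, and to $4.25$ by Bencs and Regts~\cite{BR}. The last paper also obtains $3.60$ for graphs of large girth and $3.81$ for claw-free graphs; see~\cite{FP26} for further results on claw-free graphs. In the other direction, the graphs $K_{\Delta,\Delta}$ show that $K\geq 1.59$ is necessary~\cite[Footnote 4]{RS}. The following conjecture dates from 2000; see \cite[Conjecture 3.5]{Dong}.

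\begin{conjecture*}[Sokal]
Every chromatic zero of a graph $G$ has modulus at most $2\Delta(G)$.
\end{conjecture*}

The general upper bounds above all rest on estimates for generating functions of subtrees of $G$. Bencs and Regts point out that these estimates are essentially tight, and they ask for a method that avoids them. We give such a method.

\subsection*{Our results}
Our main result is the conjecture in a stronger form.

\begin{theorem}\label{thm:main}
Let $\Delta\geq 3$ and let $G$ be a graph of maximum degree at most $\Delta$. If $\chi_G(q)=0$ for $q\in\mathbb C$, then
\[
|q-1|<2\Delta-3.
\]
In particular, $|q|<2\Delta-2$.
\end{theorem}

The chromatic zeros of paths and cycles satisfy $|q-1|\leq 1$, so the conjecture follows for all graphs. As far as we know, the bound is new even for real zeros (compare~\cite{DK,BR}). It also improves the bounds of~\cite{BR} for claw-free graphs and for graphs of large girth. Table~\ref{tab:bounds} gives a comparison for fixed degrees.

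\begin{table}[h]
\centering
\begin{tabular}{c|c|c|c|c|c|c}
$\Delta$ & 3 & 4 & 5 & 6 & 20 & 100\\
\hline
Bencs and Regts~\cite{BR} & 6.97 & 11.27 & 15.54 & 19.79 & 79.3 & 419.2\\
Theorem~\ref{thm:main} & 4 & 6 & 8 & 10 & 38 & 198
\end{tabular}
\caption{Upper bounds on the modulus of the chromatic zeros of graphs of maximum degree at most $\Delta$.}
\label{tab:bounds}
\end{table}

\subsubsection*{Large girth graphs}
In the absence of short cycles the method gives a constant below $2$. Let $K^*=1.7632\ldots$ be the solution of $K=e^{1/K}$.

\begin{theorem}\label{thm:girth}
For every $K>K^*$ there is an integer $g$ with the following property. If $\Delta\geq3$ and $G$ has maximum degree at most $\Delta$ and girth at least $g$, then every chromatic zero $q$ of $G$ satisfies $|q-1|<K(\Delta-1)$.
\end{theorem}

Note that $g$ does not depend on $\Delta$.

\subsection*{Motivation from computer science}
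By Theorem~\ref{thm:main}, if $G$ has $n$ vertices and maximum degree at most $\Delta$, then the polynomial $z^n\chi_G(1/z)$ has no zeros in the set $\{z:|1-z|>(2\Delta-3)|z|\}$, which is an open disk containing $0$. Barvinok's interpolation method~\cite{Bar}, as implemented by Patel and Regts~\cite{PR}, therefore applies. For fixed $\Delta\geq3$ and fixed $q\in\mathbb C$ with $|q-1|>2\Delta-3$, it deterministically approximates $\chi_G(q)$ with relative error $\varepsilon$ in time polynomial in $n/\varepsilon$. Thus Jerrum's range $q>2\Delta$ for counting colorings~\cite{Jer} extends to all complex $q$ with $|q|>2\Delta$. For positive integers $q$, algorithms are known with fewer colors, both deterministic~\cite{CFGZZ} and randomized~\cite{Yang}.

\subsection*{Approach}
As in~\cite{JPR,BR}, we bound ratios of chromatic polynomials by induction, and we use that deleting a vertex leaves its neighbors with degree at most $\Delta-1$. The difference lies in how the ratios are expanded and measured.

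In a random coloring, a vertex receives a given color with probability exactly $1/q$. We single out one color class, forbid it on some set of vertices, and estimate only the deviation from this exact value. The color class is an independent set, so we can use the telescoping recursion for the independence polynomial from the work of Scott and Sokal~\cite{SS05} and Weitz~\cite{Wei}. In the language of statistical physics, we expand in the density instead of the fugacity, as is done in the virial expansion~\cite{LP,PT}. The resulting small parameter $1/(q-1)$ is familiar from Nagle's subgraph expansion~\cite{Nag}.

The obstacle is that the color class interacts with the other $q-1$ colors, so the ratios in the recursion are operators and not numbers. They act on functions of an induced subgraph. We measure such a function by the $\ell^1$-norm of its M\"obius coefficients. The key observation, Lemma~\ref{lem:key}, is that applying one of our operators to a M\"obius basis function amounts to forbidding the color on more vertices. A bound that holds for all forbidden sets is therefore automatically a bound on the operator norm, and the interaction costs nothing.

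\subsection*{Organization}
Section~\ref{sec:independent} relates the chromatic polynomial to independence polynomials. Section~\ref{sec:functions} introduces the norm and the operators. Theorems~\ref{thm:main} and~\ref{thm:girth} are proved in Section~\ref{sec:bounds}, and Section~\ref{sec:remarks} discusses the limits of the method. The proofs do not depend on any of the cited results.

\section{An interpretation of the chromatic polynomial}\label{sec:independent}
Let $G=(V,E)$ be a graph and let $q\in\mathbb C$. For $W\subseteq V$ we write $\chi(W):=\chi_{G[W]}(q)$, with $\chi(\emptyset)=1$. We denote the closed neighborhood of a vertex $u$ by $N[u]$, and we abbreviate $U\cup\{u\}$ and $U\setminus\{u\}$ to $U+u$ and $U-u$.

We work in the commutative algebra
\[
\mathcal A_V:=\mathbb C[x_u:u\in V]\big/(x_u^2:u\in V),
\]
which has the monomials $x^S=\prod_{u\in S}x_u$, $S\subseteq V$, as a basis. For $U\subseteq V$ let
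\[
I_U:=\sum_{\substack{S\subseteq U\\ S\text{ independent}}}x^S
\]
be the independence polynomial of $G[U]$. Since $I_U-1$ is nilpotent, $I_U$ is invertible, and $I_U^q:=\sum_{k\geq0}\binom qk(I_U-1)^k$ is a finite sum whose coefficients are polynomials in $q$.

For $u\in V$ and $A,U\subseteq V$ we define
\[
R_u^U:=1-\frac{I_{U-u}}{I_U},\qquad Q_A^U:=\frac{I_{U\setminus A}}{I_U}.
\]
Formally, these are the probabilities that a random independent subset of $U$ contains $u$ and that it avoids $A$. If $u\notin U$, then $R_u^U=0$. If $u\in U$, then
\begin{equation}\label{eq:vertex}
I_U=I_{U-u}+x_uI_{U\setminus N[u]}.
\end{equation}
In particular $x_uI_U=x_uI_{U-u}$, and hence
\begin{equation}\label{eq:R}
R_u^U=\frac{x_uI_{U\setminus N[u]}}{I_U}=\frac{x_uI_{U\setminus N[u]}}{I_{U-u}}\qquad(u\in U).
\end{equation}

The following identities are well known; see for example~\cite{SS09}. The second one expresses the symmetry between the colors.

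\begin{lemma}\label{lem:power}
For every $q\in\mathbb C$ and $u\in V$,
\[
I_V^q=\sum_{W\subseteq V}\chi(W)x^W
\qquad\text{and}\qquad
qR_u^VI_V^q=\sum_{W\subseteq V:\,u\in W}\chi(W)x^W.
\]
\end{lemma}
\begin{proof}
All coefficients are polynomials in $q$, so we may assume that $q$ is a positive integer. The coefficient of $x^W$ in $I_V^q$ counts the ordered partitions of $W$ into $q$ possibly empty independent sets, so it equals $\chi(W)$. By~\eqref{eq:R}, the left-hand side of the second identity is $qx_uI_{V\setminus N[u]}I_V^{q-1}$. For $u\in W$ its coefficient of $x^W$ counts the same partitions, by choosing first the color of $u$, then the class of that color, and then the other classes. For $u\notin W$ the coefficient is zero.
\end{proof}

We need two expansions of $Q$. Whenever a set is listed as $A=\{u_1,\ldots,u_d\}$, we write $A_i:=\{u_1,\ldots,u_i\}$, with $A_0=\emptyset$.

\begin{lemma}\label{lem:expand}
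Let $A=\{u_1,\ldots,u_d\}\subseteq V$ and $U\subseteq V$. Then
\begin{align}
Q_A^U&=\prod_{i=1}^d\left(1-R_{u_i}^{U\setminus A_{i-1}}\right),\label{eq:product}\\
Q_A^V&=1-\sum_{i=1}^dQ_{A_{i-1}}^{V\setminus N[u_i]}\,R_{u_i}^V.\label{eq:sum}
\end{align}
\end{lemma}
\begin{proof}
The product in~\eqref{eq:product} telescopes. By~\eqref{eq:vertex} and~\eqref{eq:R},
\[
Q_{A_{i-1}}^V-Q_{A_i}^V
=\frac{x_{u_i}I_{V\setminus(N[u_i]\cup A_{i-1})}}{I_V}
=Q_{A_{i-1}}^{V\setminus N[u_i]}\,R_{u_i}^V.
\]
Summing over $i$ gives~\eqref{eq:sum}.
\end{proof}

\section{Preliminaries on set functions}\label{sec:functions}
\subsection{The norm}
Let $\mathcal F_V$ be the algebra of functions $f:2^V\to\mathbb C$ with pointwise operations. For $D\subseteq V$ define $m_D\in\mathcal F_V$ by
\[
m_D(W):=\begin{cases}1&\text{if }D\subseteq W,\\0&\text{otherwise.}\end{cases}
\]
We write $m_u:=m_{\{u\}}$, and $\one:=m_\emptyset$ for the constant function. By M\"obius inversion the $m_D$ form a basis of $\mathcal F_V$. We use the norm
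\[
\Big\|\sum_{D\subseteq V}c_Dm_D\Big\|:=\sum_{D\subseteq V}|c_D|.
\]
Clearly $|f(W)|\leq\|f\|$ for all $W$. Since $m_Dm_{D'}=m_{D\cup D'}$, we also have $\|fh\|\leq\|f\|\,\|h\|$. Consequently, if $\|f-\one\|<1$, then $f$ vanishes nowhere, and the geometric series gives
\begin{equation}\label{eq:inverse}
\|\one/f\|\leq\frac{1}{1-\|f-\one\|}.
\end{equation}
As for any $\ell^1$-norm, the operator norm of a linear map $T:\mathcal F_V\to\mathcal F_V$ is attained on the basis:
\begin{equation}\label{eq:operator norm}
\|T\|=\max_{D\subseteq V}\|Tm_D\|.
\end{equation}
When a function is used as an operator, it acts by pointwise multiplication.

\subsection{The operators}
We call $q$ \emph{admissible} for $G$ if $\chi(W)\neq0$ for all $W\subseteq V$. In that case
\[
f\mapsto\sum_{W\subseteq V}\chi(W)f(W)x^W
\]
is a linear bijection from $\mathcal F_V$ to $\mathcal A_V$. By Lemma~\ref{lem:power} it sends $\one$ to $I_V^q$. For $F=\sum_Sc_Sx^S\in\mathcal A_V$, let $[F]$ be the operator on $\mathcal F_V$ that corresponds to multiplication by $F$ under this bijection. Explicitly,
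\begin{equation}\label{eq:action}
([F]f)(W)=\frac1{\chi(W)}\sum_{S\subseteq W}c_S\,\chi(W\setminus S)f(W\setminus S).
\end{equation}
By construction $F\mapsto[F]$ is linear and $[FF']=[F][F']$.

\begin{lemma}\label{lem:rules}
Let $q$ be admissible for $G$, let $u\in V$ and let $D,U\subseteq V$.
\begin{itemize}
\item[(i)] We have $q[R_u^V]\one=m_u$.
\item[(ii)] We have $m_u[R_u^U]=[R_u^U]$.
\item[(iii)] Let $F\in\mathcal A_V$ and let $F_D$ be obtained from $F$ by setting $x_w=0$ for all $w\in D$. Then $[F](m_Df)=m_D[F_D]f$ for all $f\in\mathcal F_V$. In particular, $[F]$ commutes with $m_u$ if $F$ does not involve $x_u$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is the second identity of Lemma~\ref{lem:power}. Every monomial of $R_u^U$ contains $x_u$, so by~\eqref{eq:action} the function $[R_u^U]f$ vanishes on all sets not containing $u$. This gives (ii). For (iii), note that for $S\subseteq W$ the value $m_D(W\setminus S)$ equals $m_D(W)$ if $S\cap D=\emptyset$ and equals $0$ otherwise, and substitute this in~\eqref{eq:action}.
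\end{proof}

Part (i) suggests centering the operators. The objects of our induction are
\[
Y_u^U:=q[R_u^U]-m_u.
\]
Thus $Y_u^V\one=0$, while $Y_u^U=-m_u$ if $u\notin U$. The next lemma is the reason for our choice of norm.

\begin{lemma}\label{lem:key}
Let $q$ be admissible for $G$ and let $u\in V$. If $\|Y_u^U\one\|\leq1$ for all $U\subseteq V$, then $\|Y_u^U\|\leq1$ for all $U\subseteq V$.
\end{lemma}
\begin{proof}
Setting $x_w=0$ for $w\in D$ is an algebra homomorphism that maps $I_U$ to $I_{U\setminus D}$ for every $U$. It therefore maps $R_u^U$ to $R_u^{U\setminus D}$. By Lemma~\ref{lem:rules}(iii),
\[
Y_u^Um_D=m_D\cdot Y_u^{U\setminus D}\one.
\]
The right-hand side has norm at most $1$, and the lemma follows from~\eqref{eq:operator norm}.
\end{proof}

Finally we record what happens when a vertex is added to the graph.

\begin{lemma}\label{lem:add}
Let $v$ be a vertex of a graph $G$ and let $A$ be its set of neighbors. Suppose that $q$ is admissible for $H=G-v$, and let $V$ be the vertex set of $H$. For $U\subseteq V$ put $f_U:=[Q_A^U]\one\in\mathcal F_V$, computed in $H$. Then
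\begin{equation}\label{eq:ratio}
\chi(W+v)=q\,\chi(W)f_V(W)\qquad\text{for all }W\subseteq V.
\end{equation}
If $q$ is also admissible for $G$, then the operators of $G$ satisfy
\begin{equation}\label{eq:recursion}
\|Y_v^{U+v}\one\|=\|f_U/f_V-\one\|\qquad\text{for all }U\subseteq V.
\end{equation}
\end{lemma}
\begin{proof}
By~\eqref{eq:R} we have $R_v^{U+v}=x_vQ_A^U$. Hence the coefficient of $x^{W+v}$ in $qR_v^{U+v}I_{V+v}^q$ equals the coefficient of $x^W$ in $qQ_A^UI_V^q$, which is $q\chi(W)f_U(W)$. For $U=V$ this coefficient is $\chi(W+v)$ by Lemma~\ref{lem:power}, which proves~\eqref{eq:ratio}.

If $q$ is admissible for $G$, we may divide by $\chi(W+v)$ and obtain
\[
(Y_v^{U+v}\one)(W+v)=\frac{f_U(W)}{f_V(W)}-1.
\]
Moreover, $Y_v^{U+v}\one$ vanishes on all sets not containing $v$. So if $f_U/f_V-\one=\sum_Dc_Dm_D$, then $Y_v^{U+v}\one=\sum_Dc_Dm_{D+v}$, and~\eqref{eq:recursion} follows.
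\end{proof}

\section{Bounds on the zeros}\label{sec:bounds}
In this section we prove a technical theorem that carries out one step of the induction, and then derive Theorems~\ref{thm:main} and~\ref{thm:girth} from it. Throughout, $q\notin\{0,1\}$ and
\[
t:=\frac1{|q-1|}.
\]
For integers $d\geq0$ define the nonnegative numbers
\[
\alpha_d:=t\sum_{i=1}^d(1+t)^{d-i}\left((1+t)^{i-1}-1\right),\qquad \beta_d:=(1+t)^d-1.
\]
Summing the geometric series gives
\begin{equation}\label{eq:alpha beta}
\alpha_d+\beta_d=dt(1+t)^{d-1},\qquad 1-\alpha_d=(1+t)^{d-1}\big(1-(d-1)t\big).
\end{equation}

We will compare $[Q_A^U]\one$ with the function that would arise if the vertices of $A$ were colored independently, namely
\[
k_A:=\prod_{u\in A}k_u,\qquad\text{where}\quad k_u:=\one-\frac{m_u}q.
\]
Since $m_u^2=m_u$, we have
\begin{equation}\label{eq:k}
k_um_u=\frac{q-1}q\,m_u,\qquad \frac{\one}{k_u}=\one+\frac{m_u}{q-1},\qquad \Big\|\frac{\one}{k_u}\Big\|=1+t.
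\end{equation}
The first part of the next lemma will handle the numerator in~\eqref{eq:recursion}, and the second part the denominator. The second bound is smaller, because the symmetry between the colors removes the term of first order in $t$.

\begin{lemma}\label{lem:estimates}
Let $q$ be admissible for a graph $H$ with vertex set $V$, and let $A=\{u_1,\ldots,u_d\}\subseteq V$. Suppose that $\|Y_u^{U'}\|\leq1$ for all $u\in A$ and all $U'\subseteq V$. Let $a,b\geq0$.
\begin{itemize}
\item[(i)] If $U\subseteq V$ and $\|Y_{u_i}^{U\setminus A_{i-1}}\one\|\leq b$ for all $i$, then
\[
\Big\|\frac{[Q_A^U]\one}{k_A}-\one\Big\|\leq b\beta_d.
\]
\item[(ii)] If $\|Y_{u_j}^{V\setminus(N[u_i]\cup A_{j-1})}\one\|\leq a$ for all $j<i$, then
\[
\Big\|\frac{[Q_A^V]\one}{k_A}-\one\Big\|\leq a\alpha_d.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) Write $R_i=R_{u_i}^{U\setminus A_{i-1}}$ and $Y_i=Y_{u_i}^{U\setminus A_{i-1}}$. By Lemma~\ref{lem:rules}(ii) we have $m_{u_i}Y_i=Y_i$, so $k_{u_i}Y_i=\frac{q-1}qY_i$ by~\eqref{eq:k}. Therefore
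\begin{equation}\label{eq:factor}
[1-R_i]=k_{u_i}-\frac{Y_i}q=k_{u_i}\Big(1-\frac{Y_i}{q-1}\Big).
\end{equation}
Let $\pi_i:=([Q_{A_i}^U]\one)/k_{A_i}$, so that $\pi_0=\one$. The element $R_i$ does not involve the variables of $A_{i-1}$. Hence $[R_i]$ commutes with $k_{A_{i-1}}$ by Lemma~\ref{lem:rules}(iii). Using~\eqref{eq:product} and~\eqref{eq:factor} we get
\[
k_{A_i}\pi_i=[1-R_i](k_{A_{i-1}}\pi_{i-1})=k_{A_{i-1}}[1-R_i]\pi_{i-1}=k_{A_i}\Big(1-\frac{Y_i}{q-1}\Big)\pi_{i-1}.
\]
Dividing by $k_{A_i}$ and subtracting $\one$ gives
\[
\pi_i-\one=\Big(1-\frac{Y_i}{q-1}\Big)(\pi_{i-1}-\one)-\frac{Y_i\one}{q-1}.
\]
Thus $\|\pi_i-\one\|\leq(1+t)\|\pi_{i-1}-\one\|+tb$, and $\|\pi_d-\one\|\leq b\beta_d$ follows by induction.

(ii) Let
\[
\rho_i:=\frac{[Q_{A_{i-1}}^{V\setminus N[u_i]}]\one}{k_{A_{i-1}}}.
\]
Part (i), applied to $A_{i-1}$ and $U=V\setminus N[u_i]$, gives $\|\rho_i-\one\|\leq a\beta_{i-1}$. We now apply~\eqref{eq:sum} to $\one$. By Lemma~\ref{lem:rules}(i) we have $[R_{u_i}^V]\one=m_{u_i}/q$. By Lemma~\ref{lem:rules}(iii), $m_{u_i}$ commutes with $[Q_{A_{i-1}}^{V\setminus N[u_i]}]$. Hence
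\[
[Q_A^V]\one=\one-\frac1q\sum_{i=1}^dm_{u_i}k_{A_{i-1}}\rho_i.
\]
On the other hand, telescoping gives
\[
k_A=\one-\frac1q\sum_{i=1}^dm_{u_i}k_{A_{i-1}}.
\]
We subtract, divide by $k_A$ and use~\eqref{eq:k} to obtain
\[
\frac{[Q_A^V]\one}{k_A}-\one=-\sum_{i=1}^d\frac{m_{u_i}}{q-1}\,(\rho_i-\one)\prod_{j>i}\frac{\one}{k_{u_j}}.
\]
The norm of the right-hand side is at most $\sum_{i=1}^dt\,a\beta_{i-1}(1+t)^{d-i}=a\alpha_d$.
\end{proof}

We can now state the induction step.

\begin{theorem}\label{thm:step}
Let $v$ be a vertex of a graph $G$, with set of neighbors $A=\{u_1,\ldots,u_d\}$. Suppose that $q$ is admissible for $H=G-v$, and let $V$ be the vertex set of $H$. Let $U\subseteq V$ and $a,b\in[0,1]$. Suppose that $(d-1)t<1$ and that, in $H$,
\begin{itemize}
\item[(a)] $\|Y_u^{U'}\one\|\leq1$ for all $u\in A$ and all $U'\subseteq V$,
\item[(b)] $\|Y_{u_i}^{U\setminus A_{i-1}}\one\|\leq b$ for all $i$, and
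\item[(c)] $\|Y_{u_j}^{V\setminus(N[u_i]\cup A_{j-1})}\one\|\leq a$ for all $j<i$.
\end{itemize}
Then $q$ is admissible for $G$ and, in $G$,
\[
\|Y_v^{U+v}\one\|\leq\frac{a\alpha_d+b\beta_d}{1-a\alpha_d}.
\]
\end{theorem}
\begin{proof}
By (a) and Lemma~\ref{lem:key} we may apply Lemma~\ref{lem:estimates} to $H$. In the notation of Lemma~\ref{lem:add} it gives
\[
\|f_U/k_A-\one\|\leq b\beta_d,\qquad \|f_V/k_A-\one\|\leq a\alpha_d.
\]
Since $(d-1)t<1$, we have $\alpha_d<1$ by~\eqref{eq:alpha beta}. So $f_V$ vanishes nowhere, and $q$ is admissible for $G$ by~\eqref{eq:ratio}. Finally, by~\eqref{eq:recursion} and~\eqref{eq:inverse},
\[
\|Y_v^{U+v}\one\|=\left\|\frac{f_U/k_A-f_V/k_A}{f_V/k_A}\right\|\leq\frac{b\beta_d+a\alpha_d}{1-a\alpha_d}.\qedhere
\]
\end{proof}

\subsection{Bounds for all graphs}
For general graphs we take $a=b=1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $q$ with $|q-1|\geq2\Delta-3$. As $\Delta\geq3$, we have $q\notin\{0,1\}$ and $(\Delta-1)t<1$. We prove by induction on the number of vertices that every graph $G$ of maximum degree at most $\Delta$ has the following two properties:
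\begin{itemize}
\item[(i)] $q$ is admissible for $G$;
\item[(ii)] $\|Y_v^S\one\|\leq1$ for every vertex $v$ of degree at most $\Delta-1$ and every $S\subseteq V(G)$.
\end{itemize}
Property (i) includes $\chi_G(q)\neq0$, so this proves the theorem. Both properties hold for the graph without vertices.

Let $v$ be any vertex of $G$, and let $d$ be its degree. The neighbors of $v$ have degree at most $\Delta-1$ in $G-v$. By induction, the hypotheses of Theorem~\ref{thm:step} therefore hold with $a=b=1$ for every $U$. This proves (i).

For (ii), suppose that $d\leq\Delta-1$. If $v\notin S$, then $Y_v^S\one=-m_v$ has norm $1$. If $v\in S$, then Theorem~\ref{thm:step} and~\eqref{eq:alpha beta} give
\[
\|Y_v^S\one\|\leq\frac{\alpha_d+\beta_d}{1-\alpha_d}=\frac{dt}{1-(d-1)t}.
\]
This is at most $1$, because $(2d-1)t\leq(2\Delta-3)t\leq1$.
\end{proof}

\subsection{Bounds for large girth graphs}
When the girth is large, the forbidden vertices in condition (c) of Theorem~\ref{thm:step} are far from $u_j$. This allows us to take $a$ small.

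\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Since $K>K^*$, we can define $\theta\in(0,1)$ by $\theta^2=e^{1/K}/K$. Choose an integer $\ell\geq1$ with $\theta^\ell\leq1-\theta$, and let $g=\ell+3$. Fix $q$ with $|q-1|\geq K(\Delta-1)$. Then $q\notin\{0,1\}$ and $(\Delta-1)t\leq1/K<1$. By~\eqref{eq:alpha beta},
\begin{equation}\label{eq:contraction}
\alpha_d<1\quad\text{and}\quad\alpha_d+\beta_d\leq dt\,e^{dt}\leq\theta^2\qquad\text{for }d\leq\Delta-1.
\end{equation}

Call a vertex $v$ \emph{$r$-deep} in a set $S$ if $S$ contains all vertices at distance less than $r$ from $v$. Every vertex is $0$-deep in every set. We prove by induction on the number of vertices that every graph $G$ of maximum degree at most $\Delta$ and girth at least $g$ has the following two properties:
\begin{itemize}
\item[(i)] $q$ is admissible for $G$;
\item[(ii)] if $v$ has degree at most $\Delta-1$ and is $r$-deep in $S$, where $0\leq r\leq\ell$, then $\|Y_v^S\one\|\leq\theta^r$.
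\end{itemize}
The graph without vertices is again the base case.

Let $v$ be any vertex of $G$, with neighbors $u_1,\ldots,u_d$, and let $H=G-v$ have vertex set $V$. Condition (a) of Theorem~\ref{thm:step} holds by induction, using (ii) with $r=0$. Distinct neighbors of $v$ are at distance at least $g-2=\ell+1$ in $H$. Hence, for $j<i$, the vertex $u_j$ is $\ell$-deep in $V\setminus(N[u_i]\cup A_{j-1})$ in the graph $H$, and condition (c) holds with $a=\theta^\ell$. Theorem~\ref{thm:step} with $b=1$ now gives (i).

For (ii), suppose that $d\leq\Delta-1$. If $v\notin S$, then $r=0$ and $\|Y_v^S\one\|=1$. If $v\in S$, then $v$ is $1$-deep in $S$, so we may assume that $r\geq1$. Put $U=S-v$. A vertex at distance less than $r-1$ from $u_i$ in $H$ lies in $U$ and does not lie in $A_{i-1}$. So $u_i$ is $(r-1)$-deep in $U\setminus A_{i-1}$, and condition (b) holds with $b=\theta^{r-1}$. By Theorem~\ref{thm:step} and~\eqref{eq:contraction},
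\[
\|Y_v^S\one\|\leq\frac{\theta^\ell\alpha_d+\theta^{r-1}\beta_d}{1-\theta^\ell\alpha_d}\leq\theta^{r-1}\,\frac{\theta^2}{1-\theta^\ell}\leq\theta^r.\qedhere
\]
\end{proof}

\section{Concluding remarks}\label{sec:remarks}
The radius $2\Delta-3$ is optimal for the statement that we prove by induction. Let $G$ be the complete graph on a set $V$ of $\Delta$ vertices and let $v\in V$. Then $R_v^{\{v\}}=x_v$, and~\eqref{eq:action} gives
\[
(Y_v^{\{v\}}\one)(V)=\frac{\Delta-1}{q-\Delta+1}.
\]
This exceeds $1$ for all real $q$ with $\Delta-1<q<2\Delta-2$. A smaller disk thus requires a different induction hypothesis, for example one that treats large cliques separately.

We do not determine the optimal constant $K$, which is now known to lie between $1.59$ and $2$. Royle~\cite[Conjecture 6.6]{Roy} conjectures that it is governed by the complete bipartite graphs. Nor do we settle another conjecture of Sokal~\cite[Conjecture 9.5$''$]{Sok05}, that every chromatic zero has real part at most $\Delta$. Theorem~\ref{thm:main} gives $\operatorname{Re}(q)<2\Delta-2$. Our estimates depend on $q$ only through $|q-1|$, so by the example of $K_{\Delta,\Delta}$ they cannot reach the half-plane. It would be interesting to find a norm that satisfies Lemma~\ref{lem:key} and is also sensitive to the argument of $q$.

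\end{document}
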